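\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
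\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\HH}{\mathrm H}
\newcommand{\ho}{\widehat{\otimes}}

\begin{document}

\title{Properness of eigenvarieties for $\GL_2$ over number fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction.}

The purpose of this article is to show that the eigenvarieties of $\GL_2$ over an arbitrary number field have no holes at a totally split prime. For most number fields no Galois representations are known to be attached to the points of these spaces.

We fix a prime $p$, possibly $2$ or $3$. Let $\DD$ be the closed unit disc over a finite extension of $\Q_p$ and let $\DD^\ast:=\DD\setminus\{0\}$. Coleman and Mazur asked in \cite{CM} whether a family of eigenforms of finite slope over $\DD^\ast$ can acquire infinite slope at the origin. Following \cite{BuCa}, an eigenvariety $\cX$ is called \emph{proper} over weight space if every morphism $\DD^\ast\to\cX$ whose weight extends to $\DD$ itself extends to $\DD$.

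Properness of the eigencurve was proved in special cases in \cite{BuCa} and \cite{Ca}, and in general by Diao and Liu \cite{DL}. A second proof is due to Ye \cite{Ye}, who also raises the question for eigenvarieties of higher dimension. For Hilbert eigenvarieties, Hattori \cite{Hat} treated integral weights when $p$ is unramified with residue degrees at most two. Recently Zhu \cite{Zhu} treated all totally real fields under a hypothesis on Sen polynomials, which he removes when there is a single prime above $p$. These proofs rest either on the geometry of a Shimura variety and $q$-expansions, or on a family of global Galois representations and the density of classical points.

If the number field $F$ has a complex place there is no Shimura variety, the eigenvariety need not be flat over weight space, and its classical points are not expected to be dense. If moreover $F$ is not CM, global Galois representations are not known to exist even at classical points. To our knowledge properness was open for every field with a complex place, including the imaginary quadratic ones.

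Let $F$ be any number field and $B$ a quaternion algebra over $F$ which is split at the primes above $p$, for example $B=\mathrm M_2(F)$. Put $\bG:=\mathrm{Res}_{F/\Q}B^\times$. Let $\cX$ be the eigenvariety of $\bG$, of any tame level, constructed from overconvergent cohomology in \cite{Han} and \cite{JN}. It takes into account all cohomological degrees, and we localize at no ideal of the Hecke algebra. Our main result is:

\begin{theorem}\label{thm:main}
Suppose that $p$ splits completely in $F$. Then $\cX$ is proper over weight space: every morphism $h\colon\DD^\ast\to\cX$ extends to $\DD$.
\end{theorem}

It is deduced from a statement about one prime at a time, in which $p$ is arbitrary.

\begin{theorem}\label{thm:oneprime}
Let $\fp$ be a prime of $F$ with $F_\fp=\Q_p$. For every morphism $h\colon\DD^\ast\to\cX$, the function $h^\ast U_\fp$ extends to an invertible function on $\DD$.
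\end{theorem}

We prove nothing about $U_\fq$ when $F_\fq\neq\Q_p$. Let us describe the three ingredients of the proof.

\medskip
\noindent 1) {\it Local Galois representations in place of global ones.}

\smallskip
By Pa\v sk\=unas \cite{Pa1} and Pa\v sk\=unas--Tung \cite{PT}, local pseudodeformation rings act on every locally admissible representation of $\GL_2(\Q_p)$ with a central character. After a twist they therefore act on completed homology, for any $F$. This action has been compared with global Galois representations when those exist; see \cite{Pan} and \cite{Iv}. Here we use it on its own. The ring acts on the fibres of a vector bundle over $\DD^\ast$ with bounded eigenvalues, and this produces a family of representations of $G_{\Q_p}$ over a finite cover of the \emph{whole} disc.

\medskip
\noindent 2) {\it Crystalline periods without classical points.}

\smallskip
We need the eigenvalue of $U_\fp$ to be an eigenvalue of crystalline Frobenius on this family. On the eigencurve Kisin \cite{Ki} obtains this by interpolation from classical points, which cannot be done on $\cX$. Instead we reduce to a single admissible representation of $\GL_2(\Q_p)$ and resolve it, using the Bruhat--Tits tree, by representations whose duals are projective over an Iwasawa algebra. Each term of the resolution has its own eigencurve, on which classical points are dense. The outcome is Theorem \ref{thm:periods}.

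\medskip
\noindent 3) {\it A concavity argument at the puncture.}

\smallskip
It remains to see that the Frobenius eigenvalue of a family of periods cannot tend to $0$. This is Theorem \ref{thm:local}, a variant of the local part of \cite{DL}; the idea of reducing properness to such a statement is due to Diao and Liu. We have periods only point by point, and the Sen weights may be constant, so we give a direct proof. The differential equation satisfied by a period bounds its growth towards the puncture. The Frobenius equation and the concavity of Gauss valuations in two variables force a faster growth.

\section{Preliminaries.}

We denote by $E$ a finite extension of $\Q_p$ containing $p^{1/2}$, by $\cO$ its ring of integers and by $v$ the valuation with $v(p)=1$. Our constructions commute with finite extensions of $E$, and we enlarge $E$ when needed. Class field theory sends $p$ to a geometric Frobenius, so that the cyclotomic character is $\varepsilon(x)=x|x|$. We write $S:=E\langle z\rangle$ and $\DD=\Sp(S)$. A bounded function on $\DD^\ast$ belongs to $S$.

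\subsection{Periods in families.}\label{sec:periods}

Let $V$ be a representation of $G_{\Q_p}$ over $E$ and $a\in E^\times$. An \emph{$a$-period} of $V$ is a non-zero element of $\bD_{\rm rig}(V)^{\varphi=a,\Gamma=1}$. It lies in $\bD_{\rm cris}(V)$ by \cite{Be}. If $V$ has an $a$-period then so does its semisimplification. Let $Y=\Sp(A)$ be a smooth connected affinoid curve. We use two known results.

\begin{itemize}
\item[(P1)] Given a continuous pseudocharacter $G_{\Q_p}\to A$, there are a finite surjective map $Y'\to Y$ from a smooth connected curve and a locally free family of representations on $Y'$ with this trace. All but finitely many of its fibres are semisimple. See \cite[Lemma 7.8.11]{BC}.

\item[(P2)] Let $W$ be a locally free family on $Y$ and $a\in A^\times$. The set of points $y$ such that $W_y$ has an $a(y)$-period is finite or is all of $Y$. In the second case $\bD_{\rm rig}(W)^{\varphi=a,\Gamma=1}$ is a non-zero finite $A$-module. This holds because $(\varphi,\Gamma)$-cohomology is computed by a perfect complex in degrees $[0,2]$ compatible with base change; see \cite[\S4.4]{KPX}.
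\end{itemize}

\begin{lemma}\label{lemma:continuity}
Let $R$ be a complete local noetherian $\cO$-algebra with finite residue field and $A$ a reduced $E$-affinoid algebra. Every $\cO$-algebra map $R\to A$ is continuous and has values in the power-bounded elements.
\end{lemma}

\begin{proof}
If $A$ is a field, the kernel of $R[1/p]\to A$ is maximal, so the image of $R$ is finite over $\cO$. In general it follows that elements of $R$ have absolute value $\le1$ at all points, and elements of $\fm_R$ have absolute value $<1$. By the maximum principle the finitely many generators of $\fm_R$ become topologically nilpotent.
\end{proof}

\subsection{The centre for $\GL_2(\Q_p)$.}\label{sec:centre}

For a compact $p$-adic Lie group $J$ let $\Lambda(J):=\cO[[J]]$, a noetherian ring. If $J$ is open in a $p$-adic Lie group $J_1$, let $\Lambda(J_1):=\Lambda(J)\otimes_{\cO[J]}\cO[J_1]$ with its usual ring structure.

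Let $H:=\GL_2(\Q_p)$, with centre $Z=\Q_p^\times$, and $K:=\GL_2(\Z_p)$. Fix a continuous character $\zeta\colon Z\to\cO^\times$. Let $\fC_\zeta$ be the category of Pontryagin duals of the locally admissible smooth representations of $H$ on $\cO$-torsion modules with central character $\zeta$. These representations are the same as the locally finite ones \cite[Thm.~2.3.8]{Em}. The group $Z$ acts on objects of $\fC_\zeta$ by $\zeta^{-1}$. We write $\Lambda_\zeta(J)$ for the quotient of $\Lambda(J)$ on which the central subgroup $\Z_p^\times$ acts by $\zeta^{-1}$.

The category $\fC_\zeta$ is a product of blocks. After enlarging $E$, a block $\fB$ has finitely many irreducible objects and corresponds to a semisimple two dimensional residual representation of $G_{\Q_p}$. Let $R_\fB$ be its pseudodeformation ring with determinant $\zeta\varepsilon$. It is complete, local and noetherian. For $x\colon R_\fB\to\overline E$ let $V_x$ be the corresponding semisimple representation. Let $P_\fB$ be the sum of the projective envelopes of the irreducible objects of $\fB$.

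\begin{itemize}
\item[(L1)] The ring $R_\fB$ acts continuously and functorially on the objects of $\fB$, compatibly with Colmez's functor, and $\mathrm{End}(P_\fB)$ is a finite $R_\fB$-module. This is \cite[Thm.~1.2 and 1.3]{PT}, valid for all $p$ and all blocks.

\item[(L2)] Let $Q\in\fB$ be finite over $\Lambda(K)$ and $\Pi:=\Hom_{\rm cont}(Q,E)$. Let $\eta\colon\Q_p^\times\to\cO^\times$ be a continuous character. Let $\pi$ be the irreducible unramified principal series such that $\sum_{j=0}^{p-1}\left(\begin{smallmatrix}p&j\\0&1\end{smallmatrix}\right)$ has eigenvalues $\alpha,\beta$ on its Iwahori invariants, where $v(\alpha\beta)=k+1$ and $0<v(\alpha)<k/2$. Suppose that
$$\pi\otimes(\Sym^kE^2)^\vee\otimes(\eta^{-1}\circ\det)$$
embeds in the subspace of $\Pi$ on which $R_\fB$ acts through $x$. Then $V_x\otimes\eta\varepsilon^{-1}$ is crystalline, with Frobenius eigenvalues $\alpha,\beta$ and with jumps of the Hodge filtration at $0$ and $k+1$. In particular it has an $\alpha$-period.
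\end{itemize}

Indeed, the universal unitary completion of the representation displayed in (L2) is admissible and irreducible, and Colmez's functor sends it to the stated twist of a crystalline representation (\cite{BB}, \cite{Co}). So (L2) follows from the compatibility in (L1).

\section{Overconvergent cohomology of Iwasawa modules.}

\subsection{Distributions.}

Let $\cO_p:=\cO_F\otimes\Z_p$ and $G:=\bG(\Q_p)=\GL_2(\cO_p[1/p])$. Let $\Sigma\subset G$ be the monoid of matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with entries in $\cO_p$ such that $d$ is a unit and $c$ lies in every prime above $p$. Its group of units is the Iwahori subgroup $I$. Choose uniformizers $\varpi_\fq$ for $\fq\mid p$, let $e_\fq$ be the ramification indices, and put $t_\fq:=\mathrm{diag}(\varpi_\fq,1)$ and $t:=\prod t_\fq^{e_\fq}$.

A \emph{weight} over a reduced affinoid algebra $A$ is a pair $\lambda=(\kappa,\eta)$ of bounded continuous characters $\kappa\colon\cO_p^\times\to A^\times$ and $\eta\colon\cO_p[1/p]^\times\to A^\times$. For a large integer $s$, consider the $A$-valued functions on $\cO_p\cong\Z_p^{[F:\Q]}$ which are analytic on the polydiscs of radius $p^{-s+1/2}$. Let $\cD_\lambda$ be the closed span of the Dirac measures in the dual of this module. It is an orthonormalizable Banach $A$-module, compatible with base change. The formula
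$$\gamma\,\delta_u=\kappa(cu+d)\,\eta(\det\gamma)\,\delta_{(au+b)/(cu+d)}$$
defines an action of $\Sigma$ by operators of norm $\le1$. The element $t$ acts compactly and the action of $I$ extends to $\Lambda(I)$. Since $t$ improves the radius, finite slope parts depend neither on $s$ nor on which of the usual completions of the distributions is used.

For a $\Lambda(G)$-module $P$ we have commuting operators on $\Hom_{\Lambda(I)}(P,\cD_\lambda)$:
$$(U_\fq\phi)(m)=\sum_{g\in It_\fq I/I}g\,\phi(g^{-1}m),\qquad U:=\prod_{\fq\mid p}U_\fq^{e_\fq}.$$
They are functorial in $P$, so they come from $\Lambda(G)$-linear endomorphisms of the coinduced module $\cJ_\lambda:=\Hom_{\Lambda(I)}(\Lambda(G),\cD_\lambda)$. Hence they act on
$$\HH^i(M,\lambda):=\Ext^i_{\Lambda(I)}(M,\cD_\lambda)=\Ext^i_{\Lambda(G)}(M,\cJ_\lambda).$$
For $b\in A^\times$ we also define $\HH^i(M,\lambda,b)$ as the hyper-Ext from $M$ to the complex $U-b\colon\cJ_\lambda\to\cJ_\lambda$. There is an exact sequence
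\begin{equation}\label{eq:cone}
\cdots\to\HH^i(M,\lambda,b)\to\HH^i(M,\lambda)\stackrel{U-b}{\longrightarrow}\HH^i(M,\lambda)\to\HH^{i+1}(M,\lambda,b)\to\cdots
\end{equation}
We call a $\Lambda(G)$-module \emph{admissible} if it is finite over $\Lambda(I)$.

\begin{lemma}\label{lemma:finite}
Let $M$ be admissible and $b\in A^\times$.

a) Suppose $A=E$. The generalized eigenspace $\HH^i(M,\lambda)_b$ of $U$ is finite dimensional and has a unique stable complement on which $U-b$ is bijective. The eigenvalues of the $U_\fq$ on $\HH^i(M,\lambda)_b$ are integral.

b) The modules $\HH^i(M,\lambda,b)$ are the cohomology of a complex of finite free $A$-modules, which also computes them after any base change.
\end{lemma}

\begin{proof}
A projective resolution of $M$ over $\Lambda(G)$ is homotopy equivalent, over $\Lambda(I)$, to a resolution $F_\bullet$ by finite free modules. Transporting $U$ and $U_\fq$ gives endomorphisms $\widetilde U$ and $\widetilde U_\fq$ of the complex $\Hom_{\Lambda(I)}(F_\bullet,\cD_\lambda)$, whose terms are finite sums of copies of $\cD_\lambda$. Their matrix entries are finite sums of operators $g\mu$, with $g$ in the relevant double coset and $\mu\in\Lambda(I)$. So they have norm $\le1$ and $\widetilde U$ is compact.

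Riesz theory gives the decomposition in a). If $e$ is the Riesz projector, the bounded sequence $e\widetilde U_\fq^ne$ induces $U_\fq^n$ on $\HH^i(M,\lambda)_b$, which gives the integrality.

For b), write each term as the sum of a finite free module and a complement on which the diagonal block of $b^{-1}\widetilde U$ has norm $<1$. The corresponding block of $\widetilde U-b$ is invertible. Cancelling these blocks in the cone of $\widetilde U-b$ leaves a homotopy equivalent complex of finite free modules.
\end{proof}

By a), the functors $\HH^i(-,\lambda)_b$ turn short exact sequences of admissible modules into long exact sequences.

\subsection{The eigenvariety.}\label{sec:eigenvariety}

Fix a tame level $K^p$. Let $\Gamma_1,\dots,\Gamma_c$ be the arithmetic groups attached to the double cosets $\bG(\Q)^+\backslash\bG(\mathbb A_f)/K^pI$, and put $\HH^\ast(K^pI,\cD_\lambda):=\bigoplus_l\HH^\ast(\Gamma_l,\cD_\lambda)$. Let $\cW$ be the space of weights with $\eta(\varpi_\fq)=1$ for all $\fq$. We need only two properties of $\cX$; see \cite[\S4.2--4.3]{Han} and \cite[\S4]{JN}.

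\begin{itemize}
\item[(E1)] The weight and the functions $U_\fq$ define a finite morphism $\cX\to\cW\times\prod_{\fq\mid p}\mathbb G_m$.
\item[(E2)] If $y\in\cX$ has weight $\lambda$, the system of eigenvalues $(U_\fq(y))_\fq$ occurs in $\HH^\ast(K^pI,\cD_\lambda)$.
\end{itemize}

In loc.~cit.~the groups $\Gamma_l$ are divided by their central units. This does not affect (E2): by Hochschild--Serre, inflation is injective on a generalized eigenspace in the lowest degree where that eigenspace is non-zero.

The following link with completed homology is well known; compare \cite{Fu}.

\begin{lemma}\label{lemma:spectral}
There are admissible modules $\widetilde\HH_j$, independent of $\lambda$, and a spectral sequence $\HH^i(\widetilde\HH_j,\lambda)\Rightarrow\HH^{i+j}(K^pI,\cD_\lambda)$ compatible with the $U_\fq$.
\end{lemma}

\begin{proof}
Let $P_\bullet$ be a free resolution of $\Z$ over $\Z[\bG(\Q)^+]$. Then $C_\bullet:=P_\bullet\otimes_{\bG(\Q)^+}\Z[\bG(\mathbb A_f)/K^p]$ is a complex of free $\Z[G]$-modules, and $\Hom_I(C_\bullet,\cD_\lambda)$ computes $\HH^\ast(K^pI,\cD_\lambda)$. Let $\widetilde\HH_j$ be the homology of $\widetilde C_\bullet:=\Lambda(G)\otimes_{\Z[G]}C_\bullet$. As a $\Lambda(I)$-module it is $\bigoplus_l\HH_j(\Gamma_l,\Lambda(I))$, which is finite because arithmetic groups are of type $\mathrm{FP}_\infty$. We have $\Hom_I(C_\bullet,\cD_\lambda)=\Hom_{\Lambda(G)}(\widetilde C_\bullet,\cJ_\lambda)$, and we take the hyper-Ext spectral sequence.
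\end{proof}

\section{The local Galois representations.}

From now on $F_\fp=\Q_p$. We write $G=H\times G'$, $I=I_\fp\times I'$ and $\cD_\lambda=\cD_{\lambda_\fp}\ho\cD'$, where $\lambda_\fp=(\kappa_\fp,\eta_\fp)$.

\subsection{The central character.}

Let $\Delta\cong\Z_p^2$ be the pro-$p$ completion of $\Q_p^\times$ modulo its torsion, and $\Omega:=\cO[[\frac12\Delta]]$. Let $\chi\colon\Q_p^\times\to\Omega^\times$ be the character $u\mapsto[u]^{-1/2}$.

\begin{definition}
An admissible module $M$ is \emph{prepared} if it has a continuous action of $\Omega$ commuting with $G$, such that $M$ with the twisted action $g\ast m:=\chi(\det g)gm$ of $H$ lies in one block $\fB$ of some $\fC_\zeta$. We denote the twisted object by $M^{\rm tw}$.
\end{definition}

\begin{lemma}\label{lemma:prepared}
Let $M$ be admissible. After enlarging $E$, there are finitely many prepared modules $M_l$ such that $M[1/p]$ is a direct summand of $\bigoplus M_l[1/p]$.
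\end{lemma}

\begin{proof}
We may assume that $M$ is $p$-torsion free and that the torsion subgroup of $Z$ acts by a character. Let $\mathfrak r$ be the Jacobson radical of $\Lambda(I)$. As $M/\mathfrak rM$ is finite, a monic polynomial in the central element $p\in Z$ acts topologically nilpotently on $M$. We enlarge $E$ and decompose $M$ according to the roots of its reduction. On each summand there is then a character $\zeta$ such that $u\in Z$ acts as $\zeta(u)^{-1}[u]$, for a continuous action of $\cO[[\Delta]]$. Replace $M$ by $M\otimes_{\cO[[\Delta]]}\Omega$, which is a finite sum of copies of $M$. For the twisted action, $Z$ now acts by $\zeta^{-1}$.

The module $M^{\rm tw}$ is the inverse limit of the coinvariants of $M/\fm_\Omega^nM$ under the open subgroups of $I'$. These are finite over $\Lambda(K)$, so $M^{\rm tw}\in\fC_\zeta$. Its block components are stable under $\Omega$ and $G'$, hence under $G$. Only finitely many are non-zero because $M$ is noetherian.
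\end{proof}

Let $M$ be prepared. By (L1) the ring $R:=R_\fB\ho_\cO\Omega$ acts on $M$, and this action commutes with $G$. Twisting the universal pseudocharacter by $\chi$ gives a pseudocharacter $\mathbf t\colon G_{\Q_p}\to R$. For $x\colon R\to\overline E$ we denote again by $V_x$ the semisimple representation with trace $x\circ\mathbf t$. The main result of this section is:

\begin{theorem}\label{thm:periods}
Let $M$ be prepared, $\lambda$ a weight over $E$ and $b\in E^\times$. Suppose that $\HH^i(M,\lambda)_b$ contains an eigenvector on which $R$ acts by $x$ and $U_\fp$ acts by $a$, with $v(a)>0$. Then $V_x\otimes\eta_\fp\varepsilon^{-1}$ has an $a$-period.
\end{theorem}

Note that $a\ne0$, since $b\neq0$. We first treat projective modules, then modules killed by the kernel of $x$.

\subsection{Projective modules.}

\begin{proposition}\label{prop:projective}
Let $Q\in\fB$ be finite projective over $\Lambda_\zeta(I_\fp)$, and let $(\kappa,\eta)$ be a weight for $H$ with $\kappa\eta^2=\zeta^{-1}$ on $\Z_p^\times$. Suppose that $\Hom_{\Lambda(I_\fp)}(Q,\cD_{(\kappa,\eta)})$ contains an eigenvector on which $R_\fB$ acts by $x$ and $U_\fp$ acts by $a\neq0$, with $v(a)>0$. Then $V_x\otimes\eta\varepsilon^{-1}$ has an $a$-period.
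\end{proposition}

\begin{proof}
Keep $\eta(p)$ fixed, let $\eta|_{\Z_p^\times}$ vary in the character space $\cW_1$ of $\Z_p^\times$, and put $\kappa=\zeta^{-1}\eta^{-2}$. Over affinoids of $\cW_1$ the modules $\Hom(Q,\cD_{(\kappa,\eta)})$ are direct summands of orthonormalizable modules. On them $U_\fp$ is compact of norm $\le1$ and commutes with $R_\fB$. By \cite[\S5]{Bu} we get a curve over $\cW_1$ whose points are the systems of eigenvalues of finite slope. By \cite[\S6.4]{Ch} it is equidimensional, and the image of each irreducible component omits only finitely many points of a component of $\cW_1$. Let $Y$ be the normalization of an irreducible component through the given point, and $\alpha\in\cO(Y)^\times$ the eigenvalue of $U_\fp$.

The coefficients of the Fredholm series are bounded by $1$ on $\cW_1$, which is a union of open discs. Such a function has absolute value $1$ either everywhere or nowhere on each disc. By the maximum principle, the positive slopes are therefore bounded away from $0$ over every affinoid of $\cW_1$. So the locus of slope $0$ is open and closed, and $v(\alpha)>0$ on all of $Y$.

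Call $y\in Y$ \emph{good} if $V_y\otimes\eta_y\varepsilon^{-1}$ has an $\alpha(y)$-period. By Lemma \ref{lemma:continuity}, (P1) and (P2), a connected affinoid open of $Y$ with infinitely many good points has only good points. As $Y$ is connected, it is enough to find one such affinoid.

The curve $Y$ has a point where $\kappa$ is an integral power of the identity character. Take a connected affinoid neighbourhood of it on which $v(\alpha)$ is a constant $\sigma>0$. It contains infinitely many points $y$ with $\kappa_y(u)=u^k$ for an integer $k>2\sigma$. We show that these are good.

At such a point we may take $s=0$ in the definition of the distributions. Integration of polynomials of degree $\le k$ gives a $\Sigma$-equivariant surjection
$$\cD_{(\kappa_y,\eta_y)}\longrightarrow\Sym^kE^2\otimes(\eta_y\circ\det),$$
and $t_\fp$ has norm $\le p^{-k-1}$ on its kernel. As $\sigma<k+1$, an eigenvector for $y$ has non-zero image
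$$f\in\bigl(\Pi\otimes\Sym^kE^2\otimes(\eta_y\circ\det)\bigr)^{I_\fp},\qquad\Pi:=\Hom_{\rm cont}(Q,E).$$
We have $U_\fp f=\alpha(y)f$, and $p\in Z$ acts on $f$ by a scalar $\omega$ of valuation $k$. The smooth representation generated by $f$ is thus a quotient of an unramified principal series with parameters $\alpha(y)$ and $\beta=p\omega/\alpha(y)$. This principal series is irreducible, because $v(\beta)-v(\alpha(y))>1$. So $y$ is good by (L2).
\end{proof}

\subsection{Modules over one point of the centre.}

Let $G_1:=H\times I'$. The groups $\HH^i(N,\lambda)$ and the operator $U_\fp$ are defined as before for any $\Lambda(G_1)$-module $N$.

\begin{proposition}\label{prop:point}
Let $x\colon R_\fB\to\cO$ and $a\in E^\times$ with $v(a)>0$. Suppose that $V_x\otimes\eta_\fp\varepsilon^{-1}$ has no $a$-period. Let $N$ be a $\Lambda(G_1)$-module which is finite over $\Lambda(I)$, lies in $\fB$ as a representation of $H$, and is killed by $\ker(x)$. Then $U_\fp-a$ is bijective on $\HH^i(N,\lambda)$ for all $i$.
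\end{proposition}

\begin{proof}
The central subgroup $\Z_p^\times$ acts on $\cD_\lambda$ by $\kappa_\fp\eta_\fp^2$. If this is not $\zeta^{-1}$, all the groups vanish. Otherwise $\Ext^j_{\Lambda(\Z_p^\times)}(\zeta^{-1},\cD_\lambda)$ is $\cD_\lambda$ for $j=0,1$ and is zero for $j>1$. By the change of rings spectral sequence it then suffices to prove the statement for
$$\HH^i_\zeta(N):=\Ext^i_{\Lambda_\zeta(I)}(N,\cD_\lambda).$$
These groups, with the action of $U_\fp$, are computed by any resolution by $\Lambda_\zeta(G_1)$-modules which are projective over $\Lambda_\zeta(I)$.

\medskip
\noindent{\bf Step 1.} Let $Q:=P_\fB/\ker(x)P_\fB$. By (L1), its reduction modulo the maximal ideal of $\cO$ has finite length in $\fB$. Hence $Q$ is finite over $\Lambda(K)$. By Lemma \ref{lemma:resolution} of the Appendix it has a resolution $Q_\bullet$ in $\fB$ whose terms are finite projective over $\Lambda_\zeta(I_\fp)$.

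Put $C^\bullet:=\Hom_{\Lambda_\zeta(I_\fp)}(Q_\bullet,\cD_{\lambda_\fp})$. Both $R_\fB$ and the compact operator $U_\fp$ act on this complex. By Riesz theory $C^\bullet=C_a^\bullet\oplus C_1^\bullet$, where each $C^j_a$ is finite dimensional, and $U_\fp-a$ is nilpotent on $C_a^j$ and invertible on $C_1^j$.

We claim that $C_a^\bullet$ is acyclic. Its cohomology is killed by $\ker(x)$, because $Q$ is. If it were non-zero, the character $x$ would occur in some $C_a^j$. By Proposition \ref{prop:projective} this contradicts our hypothesis.

\medskip
\noindent{\bf Step 2.} Let $N_0:=Q\ho_\cO\Lambda(I')$. It is resolved by $Q_\bullet\ho_\cO\Lambda(I')$, so $\HH^\ast_\zeta(N_0)$ is the cohomology of
$$C^\bullet\ho\cD'=(C_a^\bullet\otimes\cD')\oplus(C_1^\bullet\ho\cD').$$
The first summand is acyclic and $U_\fp-a$ is invertible on the second. So the proposition holds for $N_0$.

\medskip
\noindent{\bf Step 3.} Let $N$ be general. Every morphism $P_\fB\to N$ factors through $Q$ and so defines a $G_1$-equivariant map $N_0\to N$. As $N$ is noetherian, the sum of the images of these maps is a finite sum, hence closed. As $P_\fB$ is a projective generator of $\fB$, this sum is $N$. We obtain a surjection $N_0^n\to N$ whose kernel satisfies the same hypotheses as $N$.

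Thus $N$ has a resolution $L_\bullet$ by finite sums of copies of $N_0$. We conclude by Step 2 and the first quadrant spectral sequence $\HH^j_\zeta(L_i)\Rightarrow\HH^{i+j}_\zeta(N)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:periods}.}

Suppose that $V_x\otimes\eta_\fp\varepsilon^{-1}$ has no $a$-period. For a subquotient $N$ of $M$ as a module over $R$ and $\Lambda(G)$, let $T^i(N)$ be the generalized eigenspace for $(x,a)$ in $\HH^i(N,\lambda)_b$. These spaces are finite dimensional and form long exact sequences. We must show that $T^\ast(M)=0$.

Assume first that $N$ is killed by $\ker(x)$, and put $\chi_x:=x\circ\chi$. Then $N^{\rm tw}=N\otimes(\chi_x\circ\det)$. We have $\HH^i(N,\lambda)=\HH^i(N^{\rm tw},\lambda')$, compatibly with $U_\fp$, where $\lambda'$ is obtained from $\lambda$ by replacing $\eta_\fp$ with $\eta_\fp\chi_x$. Proposition \ref{prop:point} applies to $N^{\rm tw}$ and gives $T^\ast(N)=0$.

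Next let $f\in\ker(x)$, and suppose that $T^\ast$ vanishes on the kernel and on the cokernel of $f\colon N\to N$. Then $f$ is bijective on each $T^i(N)$. It is also nilpotent there, so $T^\ast(N)=0$. Let $f_1,\dots,f_n$ generate $\ker(x)$. By descending induction on $j$, the functors $T^\ast$ vanish on all subquotients killed by $f_1,\dots,f_j$. The case $j=0$ is our claim. \qed

\section{Periods over a punctured disc.}

This section is independent of the previous two. We prove:

\begin{theorem}\label{thm:local}
Let $Y$ be a smooth connected affinoid curve, $W$ a locally free family of two dimensional representations of $G_{\Q_p}$ on $Y$, and $a\in\cO(Y)$. Suppose that for uncountably many $y\in Y$ we have $a(y)\neq0$ and $W_y$ has an $a(y)$-period. Then $a$ has no zero on $Y$.
\end{theorem}

The curve $\{a\ne0\}$ is connected and is a countable union of affinoids. So by (P2) there is a period at each of its points. Suppose that $a$ has a zero. After enlarging $E$ and restricting to a small disc around it, we may assume that $Y=\DD$ and that $a$ is $z^m$ times a unit, with $m\ge1$. We shall derive a contradiction.

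\subsection{Solutions at one point.}

The module $\bD_{\rm rig}(W)$ has a model $\bD$ which is finite projective over the ring of functions on $\DD\times\{0<v(T)\le r_0\}$, for some $r_0<1/(p-1)$; see \cite[\S2.2]{KPX}. The Lie algebra of $\Gamma$ acts on $\bD$ by an operator $\nabla$, lying over the derivation $\log(1+T)(1+T)\frac d{dT}$. We realize $\bD$ as a direct summand of a finite free module, so that its elements have coordinates.

Let $z\ne0$ be a point of $\DD$ with values in a complete extension $L$ of $E$, and put $\rho:=v(z)$. A \emph{solution at $z$} is an element $y\in\bD\ho_SL$ with $\varphi(y)=a(z)y$ and $\nabla y=0$. Let $v_r(y)$ be the minimum of the Gauss valuations of its coordinates on the circle $v(T)=r$. All constants below are independent of $z$, $L$ and $y$.

The linearization of $\varphi$ and its inverse are given by matrices which are analytic on the whole disc $\DD$. Hence $v_{r/p}(\varphi y)-v_r(y)$ is bounded in terms of $r$ only. For a non-zero solution this gives
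\begin{equation}\label{eq:frob}
v_{r/p}(y)=v_r(y)-m\rho+O_r(1).
\end{equation}

Fix a root of unity $\xi\in E$ of $p$-power order such that $r_1:=v(\xi-1)\le r_0/p$. Define a coordinate $\tau$ near $T=\xi-1$ by $1+T=\xi\exp(p^c\tau)$. The restriction of $\bD$ to $\tau=0$ is free, since $S$ is a principal ideal domain. So for $c$ large the restriction of $\bD$ to $|\tau|\le1$ is free over $S\langle\tau\rangle$. In a basis we have
$$\nabla=\tau\frac d{d\tau}+\sum_{k\ge0}\Theta_k\tau^k,\qquad\Theta_k\in\mathrm M_2(S),\quad\Theta_k\to0.$$
A solution at $z$ has an expansion $\sum y_k\tau^k$, with $y_k\in L^2$, and
\begin{equation}\label{eq:recursion}
\bigl(k+\Theta_0(z)\bigr)y_k=-\sum_{j<k}\Theta_{k-j}(z)\,y_j.
\end{equation}

\begin{lemma}\label{lemma:jets}
There are a positive integer $C_1$ and a constant $C$ such that every non-zero solution satisfies
$$\min_{k\le C_1(\rho+1)}v(y_k)-C(\rho+1)\ \le\ v_{r_1}(y)\ \le\ \min_{k\ge0}v(y_k)+C.$$
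\end{lemma}

\begin{proof}
The second inequality holds because the disc $|\tau|\le1$ lies in the circle $v(T)=r_1$.

For the first, let $f$ be a coordinate of $y$ with $v_{r_1}(f)=v_{r_1}(y)$. The function $r\mapsto v_r(f)$ is concave and is at least $v_r(y)$. Apply (\ref{eq:frob}) with $r=r_1$ and with $r=pr_1$. We find that the left slope of $v_r(f)$ at $r_1$ exceeds its right slope by at most $C_1(\rho+1)$. This difference is the number of zeros of $f$ on the circle $v(T)=r_1$.

Write $T=(\xi-1)(1+w)$ and $f=\sum f_kw^k$. If $k$ is the number of zeros of $f$ in the residue disc $|w|<1$, then $v(f_k)=v_{r_1}(f)$, and we have just seen that $k\le C_1(\rho+1)$. On the other hand $f$ is obtained from $\sum y_j\tau^j$ by applying one of finitely many fixed $S\langle\tau\rangle$-linear forms. Moreover $\tau$ is a power series in $(\xi-1)p^{-c}w$ with integral coefficients and no constant term. Therefore $v(f_k)\ge\min_{j\le k}v(y_j)-ck-O(1)$.
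\end{proof}

\subsection{The initial terms.}

Let $d_k:=\det(k+\Theta_0)\in S$. A period satisfies $y=a(z)\psi(y)$, where $\psi$ is the usual left inverse of $\varphi$, so it converges for $0<v(T)\le r_0$. Thus there is a non-zero solution at every closed point of $\DD^\ast$, and by (\ref{eq:recursion}) some $d_k$ vanishes at that point. As there are uncountably many points, $d_{k_\ast}=0$ in $S$ for some $k_\ast\ge0$. Hence
$$d_k=(k-k_\ast)(k+\beta)\qquad\text{for some }\beta\in S.$$
Fix $k_0>k_\ast$ such that $k+\beta(0)\ne0$ for all $k\ge k_0$.

Let $\cL\subset S^{2k_0}$ be the module of tuples $(y_k)_{k<k_0}$ satisfying (\ref{eq:recursion}) over $S$ for $k<k_0$. It is a direct summand of $S^{2k_0}$. Over the fraction field of $S$, each of its elements extends uniquely to a formal horizontal section. So $\cL$ has rank at most $2$.

\begin{lemma}\label{lemma:rank}
The module $\cL$ has rank at most $1$.
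\end{lemma}

\begin{proof}
Suppose that it has rank $2$. Let $z\in\DD^\ast$ be a closed point with $d_k(z)\ne0$ for all $k\ge k_0$; this excludes countably many points. Then the completion of $\bD_z$ at $T=\xi-1$ has two independent horizontal sections. The same holds at the conjugates of $\xi$, which are permuted by $\Gamma$. So $W_z$ is de Rham \cite[\S5]{Be} and its Sen weights, the eigenvalues of $\Theta_0(z)$, are integers $\le0$. They are greater than $-k_0$ by the choice of $z$.

By the $p$-adic monodromy theorem $W_z$ is potentially semistable. By weak admissibility its Frobenius slopes lie in $[0,k_0)$. One of these slopes is $v(a(z))$, which is impossible when $v(z)$ is large.
\end{proof}

The number $\beta(0)$ may be a $p$-adic Liouville number. We can therefore control the denominators in (\ref{eq:recursion}) only on certain annuli.

\begin{lemma}\label{lemma:annuli}
There are a constant $C_2$ and arbitrarily large rational numbers $\rho_1$ with the following property. Put $\rho_0:=\lceil\sqrt{\rho_1}\,\rceil$. Every solution at a point with $\rho_0\le\rho\le\rho_1$ satisfies
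$$v_{r_1}(y)\ge\min_{k<k_0}v(y_k)-C_2\rho.$$
\end{lemma}

\begin{proof}
Put $\mu(n):=\max_{k_0\le k\le n}v(k+\beta(0))$. We claim that $\mu(n)\le\log_p(n+1)$ for infinitely many $n$. This is clear if $\mu$ is bounded. Otherwise $\mu(n+1)>\mu(n)$ for infinitely many $n$. For such $n$, if $k$ attains the maximum $\mu(n)$, then $\mu(n)=v(n+1-k)$, which proves the claim.

Take such an $n$, large, and define $\rho_1$ by $C_1(\rho_1+1)=n$. Let $\rho_0\le\rho\le\rho_1$. Then
$$v\bigl(\beta(z)-\beta(0)\bigr)\ge\rho_0-O(1)>\mu(n),$$
so $v(k+\beta(z))=v(k+\beta(0))$ for $k_0\le k\le n$. Let $n':=\lfloor C_1(\rho+1)\rfloor\le n$, and let $k_1$ attain the maximum $\mu(n')$. For the other $k$ in $[k_0,n']$ we have $v(k+\beta(0))\le v(k-k_1)$. Since $v(j!)\le j$, it follows that
$$\sum_{k=k_0}^{n'}v(d_k(z))\le\mu(n)+3n'=O(\rho),$$
with a constant independent of $n$. By (\ref{eq:recursion}) we have $v(y_k)\ge\min_{j<k}v(y_j)-v(d_k(z))-O(1)$ for $k_0\le k\le n'$. Hence $\min_{k\le n'}v(y_k)\ge\min_{k<k_0}v(y_k)-O(\rho)$, and we apply Lemma \ref{lemma:jets}.
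\end{proof}

\subsection{Proof of Theorem \ref{thm:local}.}

\noindent{\bf Step 1.} Let $\rho_0,\rho_1$ be as in Lemma \ref{lemma:annuli}, and let $A$ be the ring of functions on the annulus $\rho_0\le v(z)\le\rho_1$. It is a principal ideal domain. By (P2), the module $\bD_{\rm rig}(W\otimes_SA)^{\varphi=a,\Gamma=1}$ is finite, free and non-zero. Let $\mathbf y$ be a member of a basis. As $\mathbf y=a\psi(\mathbf y)$, it lies in $\bD\ho_SA$. It is non-zero at every closed point of the annulus, since otherwise we could divide it by a generator of the ideal of that point.

The initial terms $(\mathbf y_k)_{k<k_0}$ belong to $\cL\otimes_SA$. By Lemma \ref{lemma:annuli} they do not all vanish at any closed point. So by Lemma \ref{lemma:rank} the module $\cL$ has rank one, with generator $\ell$ say, and after multiplying $\mathbf y$ by a unit of $A$ we have
$$(\mathbf y_k)_{k<k_0}=\ell.$$
The entries of $\ell$ generate the unit ideal of $S$. Thus $v(\ell(z))$ is bounded above and below on all of $\DD$.

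\medskip
\noindent{\bf Step 2.} For $\rho\in[\rho_0,\rho_1]$ and $0<r\le r_0$, let $\nu(\rho,r)$ be the minimum of the Gauss valuations of the coordinates of $\mathbf y$ at $v(z)=\rho$, $v(T)=r$. It is an infimum of affine functions of $(\rho,r)$, hence concave. We apply Lemmas \ref{lemma:jets} and \ref{lemma:annuli} and formula (\ref{eq:frob}) at the Gauss point of the circle $v(z)=\rho$. For every $n\ge1$ we get
$$-C_3\rho\le\nu(\rho,r_1)\le C_3,\qquad\nu(\rho,p^{-n}r_1)=\nu(\rho,r_1)-nm\rho+O_n(1).$$
Neither $C_3$ nor the implied constants depend on $\rho_1$.

Fix $n>C_3$. Define $\theta\in(0,1)$ by $\theta+(1-\theta)p^{-n-1}=p^{-n}$, and let $\rho:=\theta\rho_1+(1-\theta)\rho_0$. By concavity,
$$\nu(\rho,p^{-n}r_1)\ \ge\ \theta\,\nu(\rho_1,r_1)+(1-\theta)\,\nu(\rho_0,p^{-n-1}r_1).$$
The left side is at most $-nm\theta\rho_1+O_n(1)$. The right side is at least $-C_3\theta\rho_1-O_n(\rho_0)$. Dividing by $\theta\rho_1$ and letting $\rho_1\to\infty$, we obtain $nm\le C_3$. This is the desired contradiction. \qed

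\section{Properness.}

\subsection{Proof of Theorem \ref{thm:oneprime}.}

Let $h\colon\DD^\ast\to\cX$ be a morphism. Its weight is a character whose values are bounded functions, so it extends to a weight $\lambda=(\kappa,\eta)$ over $S$. By (E2) and Lemmas \ref{lemma:finite} and \ref{lemma:spectral}, the functions $h^\ast U_\fq$ are bounded by $1$. Hence $a:=h^\ast U_\fp$ and $b:=h^\ast U$ belong to $S$. They have no zero on $\DD^\ast$. Suppose that $a(0)=0$. After shrinking $\DD$ we have $v(a)>0$ everywhere.

\medskip
\noindent{\bf Step 1.} We construct a vector bundle on $\DD^\ast$ with an action of a ring $R$ as in Section 4.

For each $z\in\DD^\ast$, the eigenvalue $a(z)$ occurs in some $\HH^i(\widetilde\HH_j,\lambda_z)_{b(z)}$, by (E2) and Lemma \ref{lemma:spectral}. One pair $(i,j)$ works for uncountably many $z$. The groups $\HH^i(M,\lambda_z)$ depend only on $M[1/p]$. So by Lemma \ref{lemma:prepared} and (\ref{eq:cone}), there is a prepared module $M$ such that $a(z)$ is an eigenvalue of $U_\fp$ on $\HH^i(M,\lambda_z,b(z))$ for uncountably many $z$. Let $R$ and $\mathbf t$ be the ring and the pseudocharacter attached to $M$.

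By Lemma \ref{lemma:finite} b), the modules $\HH^i(M,\lambda,b)$ over the closed annuli of $\DD^\ast$ glue to a coherent sheaf with an action of $R[U_\fp]$. Let $\cN_0$ be its torsion free quotient. Outside a countable set, the fibre of $\cN_0$ at $z$ is $\HH^i(M,\lambda_z,b(z))$. The function $\det(U_\fp-a\,|\,\cN_0)$ thus has uncountably many zeros, so it vanishes. Therefore the generalized kernel $\cN$ of $U_\fp-a$ is an $R$-stable subbundle of $\cN_0$, of rank $e\ge1$.

\medskip
\noindent{\bf Step 2.} We extend a system of eigenvalues of $R$ across the puncture.

For $f\in R$ let $P_f$ be its characteristic polynomial on $\cN$. By Lemma \ref{lemma:continuity} the eigenvalues of $f$ on every fibre are integral. So the coefficients of $P_f$ are bounded, and $P_f\in S[X]$. Let $\cK$ be the fraction field of $S$. The elements of $R\otimes_\cO\cK$ act on the generic fibre of $\cN$ with traces in $\cK$, hence with characteristic polynomials in $\cK[X]$.

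Choose a system of eigenvalues $\mathbf x$ of $R$ on the generic fibre, over an algebraic closure of the field of meromorphic functions on $\DD^\ast$. Every element of the $\cK$-algebra generated by $\mathbf x(R)$ has degree $\le e$ over $\cK$. This algebra is therefore a finite field extension $\cK'$ of $\cK$. Let $S'$ be the integral closure of $S$ in $\cK'$. Then $Y:=\Sp(S')$ is a smooth connected curve, finite and surjective over $\DD$. Since $P_f(\mathbf x(f))=0$, we have a homomorphism
$$\mathbf x\colon R\longrightarrow S',$$
which is continuous by Lemma \ref{lemma:continuity}.

Let $y\in Y$ lie over $z\ne0$. For each $f\in R$, the value $\mathbf x_y(f)$ is an eigenvalue of $f$ on the fibre $\cN_z$. Only finitely many characters of $R$ occur in $\cN_z$, and $R[1/p]$ is not a finite union of proper subspaces. So $\mathbf x_y$ is one of these characters.

\medskip
\noindent{\bf Step 3.} By (\ref{eq:cone}), for all $y$ outside a countable set the system $(\mathbf x_y,a(y))$ occurs in $\HH^i(M,\lambda_z)_{b(z)}$ or in $\HH^{i-1}(M,\lambda_z)_{b(z)}$. By Theorem \ref{thm:periods}, the representation $V_{\mathbf x_y}\otimes\eta_{\fp,z}\varepsilon^{-1}$ then has an $a(y)$-period.

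We apply (P1) to the pseudocharacter $(\mathbf x\circ\mathbf t)\,\eta_\fp\varepsilon^{-1}$. It gives a family $W$ on a finite cover $Y'$ of $Y$ which satisfies the hypothesis of Theorem \ref{thm:local}. So $a$ has no zero on $Y'$. As $Y'\to\DD$ is surjective, this contradicts $a(0)=0$. \qed

\subsection{Proof of Theorem \ref{thm:main}.}

Theorem \ref{thm:oneprime} applies to every prime above $p$. Thus the composite of $h$ with the morphism in (E1) extends to $\DD$. The pull-back of $\cX$ along this extension is $\Sp(A)$ for a finite $S$-algebra $A$, and $h$ gives an $S$-algebra map $A\to\cO(\DD^\ast)$. Its values are integral over $S$, hence bounded, hence in $S$. The resulting map $\DD\to\Sp(A)\to\cX$ extends $h$. \qed

\section{Appendix: Resolutions from the tree.}

The construction of admissible representations by gluing along an edge of the tree is due to Pa\v sk\=unas; see \cite{Pa2}. We give the form that we need, with a proof valid for all $p$.

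\begin{lemma}\label{lemma:resolution}
Let $Q\in\fB$ be finite over $\Lambda(K)$. Then $Q$ has a resolution in $\fB$ by objects which are finite projective over $\Lambda_\zeta(I_\fp)$.
\end{lemma}

\begin{proof}
As $\Lambda(K)$ is noetherian, it is enough to find one such object surjecting onto $Q$. Let $w:=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$, which normalizes $I_\fp$, and $K':=wKw^{-1}$. The subgroup $H^0\subset H$ of matrices with unit determinant is the amalgam $K\ast_{I_\fp}K'$.

Choose surjections $f\colon L:=\Lambda_\zeta(K)^n\to Q$ and $f'\colon L':=\Lambda_\zeta(K')^n\to Q$. Both $L$ and $L'$ are free over $\Lambda_\zeta(I_\fp)$ of rank $n(p+1)$. Over this ring each of $f$, $f'$ factors through the other. So the three maps $(f,0)$, $(f,f')$ and $(0,f')$ from $L\oplus L'$ to $Q$ differ by automorphisms of $L\oplus L'$. We deduce a $\Lambda_\zeta(I_\fp)$-linear isomorphism $L\oplus L\cong L'\oplus L'$ which identifies $(f,0)$ with $(f',0)$.

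The actions of $K$ and $K'$ now glue to an action of $H^0$ on $L\oplus L$, for which the map to $Q$ is equivariant. Let $Z$ act by $\zeta^{-1}$ and induce from $ZH^0$, which has index two, to $H$. The result is an object of $\fC_\zeta$ which is finite free over $\Lambda_\zeta(I_\fp)$ and surjects onto $Q$. Its component in $\fB$ is a direct summand, and has the required properties.
\end{proof}

\end{document}
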